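\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper,margin=3.2cm]{geometry}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{quest}[lemma]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Or}{\mathrm{O}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Isom}{\mathrm{Isom}}
\newcommand{\inte}{\operatorname{int}}

\title{The Euler characteristic of closed hyperbolic $4$--manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that all but finitely many positive even integers are Euler characteristics of closed orientable hyperbolic $4$--manifolds, and that all but finitely many positive integers occur if orientability is dropped. This determines the volume spectrum of closed hyperbolic $4$--manifolds up to a finite set. We do the same for cusped manifolds of dimension $8$ and $10$. The proof mixes the sheets of cyclic coverings of different manifolds that contain a common totally geodesic hypersurface.
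\end{abstract}

\maketitle

\section{Introduction}

Which integers are Euler characteristics of closed hyperbolic $4$--manifolds? Since $\mathrm{Vol}(M)=\frac{4\pi^2}{3}\chi(M)$, this amounts to asking for their volumes (see the survey \cite{M}). Two restrictions are classical: $\chi(M)$ is positive, and it is even if $M$ is orientable, because the signature of $M$ vanishes. We show that, finitely many values aside, there are no others.

\begin{thm}\label{thm:closed}
Every sufficiently large integer is the Euler characteristic of a closed hyperbolic $4$--manifold, which can be taken orientable if the integer is even.
\end{thm}

Throughout, hyperbolic manifolds are complete, have finite volume, and are connected unless we say otherwise. They need not be orientable.

For cusped $4$--manifolds every positive integer occurs, by a theorem of Ratcliffe and Tschantz \cite{RT}. The closed case has been approached through individual examples: Davis's manifold with $\chi=26$ \cite{D}, those of Conder and Maclachlan with $\chi=8$ and $16$ \cite{CM}, and two non-orientable ones with $\chi=17$ (\cite{RT2}, see also \cite[Section 5.3]{C}). The coverings of finitely many such examples always miss infinitely many even values, and we know of no earlier construction that avoids this defect. In the larger class of closed oriented properly convex projective $4$--manifolds, all non-negative even integers occur \cite[Corollary 4.3]{T}.

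Small cusped manifolds are also known in higher dimensions \cite{ERT,EH,BE}. In dimension $6$ they attain the minimum $|\chi|=1$ \cite{ERT}. Our method applies to the next two even dimensions.

\begin{thm}\label{thm:cusped}
Let $n=8$ or $10$. Every sufficiently large integer equals $|\chi(M)|$ for some cusped hyperbolic $n$--manifold $M$, which can be taken orientable if the integer is even.
\end{thm}

Both results come from a general statement on arithmetic lattices.

\begin{thm}\label{thm:main}
Let $n\geq4$ be even, let $\Gamma<\Isom(\Hy^n)$ be an arithmetic lattice, and let $d$ be the greatest common divisor of the indices of its torsion-free finite-index subgroups. Then every sufficiently large multiple of $d$ is the index of a torsion-free subgroup $\Delta<\Gamma$.

If $\Gamma$ is cocompact and $\rho>0$ is fixed, this remains true, for the same $d$, under the further requirement that $\Hy^n/\Delta$ have systole greater than $\rho$.
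\end{thm}

This is an asymptotic analogue of the theorem of Edmonds, Ewing and Kulkarni \cite{EEK}, which describes the indices of torsion-free subgroups of Fuchsian groups. For Kleinian groups, Jones and Reid \cite{JR} showed that the smallest such index is not controlled by the orders of the finite subgroups.

\subsection{Consequences and questions}

The manifolds of Theorem \ref{thm:closed} all cover a single compact orbifold, so the second part of Theorem \ref{thm:main} applies to them.

\begin{cor}\label{cor:volumes}
For every $\rho\geq0$, the volumes of the closed orientable hyperbolic $4$--manifolds with systole greater than $\rho$ are all but finitely many of the positive multiples of $8\pi^2/3$. Without orientability, the same holds with $4\pi^2/3$.
\end{cor}

For a torsion-free lattice we have $d=1$. This gives the following, with no assumption on the first Betti number.

\begin{cor}
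An arithmetic hyperbolic manifold of even dimension $n\geq4$ has a connected covering of every sufficiently large degree.
\end{cor}

Our proof does not identify the finitely many exceptions in Theorem \ref{thm:closed}, nor does it give an explicit bound for them.

\begin{quest}
Is there any exception at all? In particular, is there a closed orientable hyperbolic $4$--manifold with $\chi=2$?
\end{quest}

In higher dimensions, numerators of zeta values, such as $691$, enter the covolume formula for arithmetic lattices. One should therefore not expect Theorem \ref{thm:main} alone to answer the next question.

\begin{quest}
Does Theorem \ref{thm:closed} have an analogue in even dimensions $n\geq6$, or Theorem \ref{thm:cusped} in even dimensions $n\geq12$?
\end{quest}

\subsection{On the proof}

Our argument loosely resembles the method by which Kolpakov, Riolo and Tschantz \cite{KRT} realised every integer as the signature of a cusped hyperbolic $4$--manifold. They begin with one seed manifold having a distinguished cusp. They then take two cyclic coverings, whose degrees can be varied independently because the way that cusp lifts is under control. One of the degrees is kept odd so as not to lose the contribution of the cusp.

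In our setting a totally geodesic hypersurface takes the place of the cusp. If it is two-sided and non-separating, it lifts homeomorphically to each cyclic covering dual to it. Hence, when two seeds $X$ and $X'$ contain the \emph{same} such hypersurface, we can arrange $a$ sheets of $X$ and $b$ sheets of $X'$ in one cycle. The result has Euler characteristic $a\chi(X)+b\chi(X')$, where $a$ and $b$ are independent.

The work lies in finding seeds that share a hypersurface and still have the right greatest common divisor. First, for each prime $p$, we embed a hypersurface in a covering of degree prime to $p$. Then we pass from these different hypersurfaces to a common one through auxiliary manifolds, whose own Euler characteristics cancel out of the computation.

Several ingredients are borrowed. Hypersurfaces were embedded by means of congruence subgroups by Millson \cite{Mi} and Lubotzky \cite{L}. Gluing along them goes back to Gromov and Piatetski-Shapiro \cite{GPS}, and was done in prescribed patterns in \cite{GL}. Our auxiliary manifolds come from separating a free product of hypersurface groups, as in Agol's inbreeding \cite{A}. The comparison of the orders of finite orthogonal groups is in the manner of Minkowski.

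\subsection{Structure of the paper}

Section \ref{sec:prelim} introduces the cut-and-paste operation and three Coxeter groups, and reduces Theorems \ref{thm:closed} and \ref{thm:cusped} to Theorem \ref{thm:main}. The latter is proved in Section \ref{sec:proofs}.

\section{Preliminaries}\label{sec:prelim}

From now on $n\geq4$ is even. Recall that the volume of a hyperbolic $n$--orbifold is $\frac12\mathrm{Vol}(S^n)\,|\chi|$, and that $\chi$ is multiplicative under finite coverings.

\subsection{Arithmetic lattices and walls}\label{sec:walls}

Let $\Gamma<\Isom(\Hy^n)$ be an arithmetic lattice, and put $\OO=\Hy^n/\Gamma$. As $n$ is even, $\Gamma$ is of simplest type \cite{VS}. That is, there are a totally real field $k\subset\mathbb R$ and a quadratic form $q$ on $k^{n+1}$, of signature $(n,1)$ and positive definite at the other real places, with the following properties. The group $\Gamma$ is contained in the group $\Or^+(q,k)$ of $k$--rational isometries preserving the hyperboloid $\Hy^n$, and has finite index in the stabiliser of a lattice $L\subset k^{n+1}$ over the integers of $k$. It is cocompact exactly when $q$ is anisotropic over $k$. We write $\langle\cdot,\cdot\rangle$ for the bilinear form with $\langle v,v\rangle=q(v)$, and $\Gamma(\fm)$ for the kernel of the action of $\Gamma$ on $L/\fm L$.

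Fix $v_0\in L$ with $q(v_0)>0$. The \emph{walls} are the hyperplanes $v^\perp\subset\Hy^n$ with $v\in\Gamma v_0$. They form a locally finite family, and the stabiliser of a wall acts on it with finite covolume. Two walls $v^\perp,w^\perp$ cross if and only if $|\langle v,w\rangle|<q(v_0)$. Otherwise $|\langle v,w\rangle|/q(v_0)$ is the hyperbolic cosine of their distance. If this ratio is $1$, the walls are equal or tangent at infinity, and tangency requires $q$ to be isotropic. For every $c>0$ the set
\begin{equation}\label{eq:F}
F_c=\{\pm\langle v,w\rangle : v,w\in\Gamma v_0\}\cap[-c,c]
\end{equation}
is finite. Indeed, it lies in a fractional ideal, and the other Galois conjugates of its elements are bounded by the Cauchy--Schwarz inequality.

We shall use two further results.

\begin{thm}[Bergeron--Haglund--Wise \cite{BHW}]\label{thm:BHW}
Let $\Delta$ be an arithmetic lattice of simplest type, $\Lambda<\Delta$ a geometrically finite subgroup, and $E\subset\Delta\setminus\Lambda$ a finite set. Then some finite-index subgroup of $\Delta$ contains $\Lambda$ and is disjoint from $E$.
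\end{thm}

The other is Klein's combination theorem, in the form given by Poincar\'e's polyhedron theorem \cite{R}. Suppose that finitely many discrete groups have finite-sided Dirichlet polyhedra whose complements are pairwise at positive distance. Then they generate their free product, and the intersection of the polyhedra is a finite-sided fundamental polyhedron for it. In particular, the free product is geometrically finite.

\subsection{Swapping along hypersurfaces}\label{sec:swap}

A \emph{cover} of $\OO$ will mean a manifold $M=\Hy^n/\Delta$, with $\Delta<\Gamma$ torsion-free and of finite index $\deg M$. A wall $H$ is \emph{embedded for} $\Delta$ if its $\Delta$--translates are pairwise equal or disjoint. Writing $\Delta_H$ for its stabiliser, we then get a properly embedded submanifold $\Sigma=H/\Delta_H$ of $M$, possibly one-sided. We call $\Sigma$ a \emph{hypersurface}. Its \emph{type} is the $\Gamma$--conjugacy class of the pair $(H,\Delta_H)$.

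Suppose that $\Sigma\subset M$ and $\Sigma'\subset M'$ have the same type, represented by $(H,\Lambda)$. Cutting either manifold along its hypersurface creates a boundary
$$S=\big(H\times\{\text{the two sides of }H\}\big)/\Lambda .$$
The manifold is recovered by identifying $x\in S$ with $\iota(x)$, where $\iota$ exchanges the sides. Let us instead identify each point $x$ in the boundary of the first manifold with the point $\iota(x)$ in the boundary of the second. We denote the result, which may be disconnected, by $M*M'$.

Over a small chart of $\OO$, this operation only cuts some sheets into half-balls and pairs the half-balls differently. Hence $M*M'$ is a disjoint union of covers of $\OO$, of total degree
$$\deg (M*M')=\deg M+\deg M'.$$
Hypersurfaces disjoint from $\Sigma$ and $\Sigma'$ survive in $M*M'$, with the same type. The following facts are immediate from the definition.
\begin{enumerate}
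\item[(S1)] Every component of $M*M'$ contains a component of $M'\setminus\Sigma'$. In particular, $M*M'$ is connected if $\Sigma'$ does not separate $M'$.
\item[(S2)] If $\Sigma$ and $\Sigma'$ are two-sided and non-separating, then $M*M'$ is connected, and each of its two seams is a non-separating hypersurface of the same type.
\end{enumerate}
For $M=M'$, the manifold in (S2) is the cyclic double covering dual to $\Sigma$.

\subsection{Three Coxeter groups}

Let $Y(a,b,c)$ be the simply laced Coxeter diagram made of three paths, with $a$, $b$ and $c$ edges, issuing from one node. We consider three reflection groups $\Gamma_n<\Isom(\Hy^n)$.
\begin{itemize}
\item $\Gamma_4$ has the linear diagram $[5,3,3,3]$, and its chamber is a compact simplex \cite{JKRT}.
\item $\Gamma_8$ has diagram $Y(1,3,4)$, and its chamber is a non-compact simplex of finite volume \cite{JKRT}.
\item $\Gamma_{10}$ has diagram $Y(1,2,7)$ together with a twelfth node, joined to the end of the long path by an edge labelled $\infty$. Its chamber is a non-compact pyramid of finite volume \cite{Tu}.
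\end{itemize}
Normalise the simple roots $\alpha_i$ by $q(\alpha_i)=1$. Let $L$ be the lattice spanned by the first $n+1$ of them, over $\Z[\varphi]$ with $\varphi=\frac{1+\sqrt5}2$ if $n=4$, and over $\Z$ otherwise. Let $C=(2\langle\alpha_i,\alpha_j\rangle)$ be their Cartan matrix. The twelfth root of $\Gamma_{10}$ also lies in $L$: it generates the orthogonal complement of the unimodular sublattice corresponding to $Y(1,2,6)$. Each $\Gamma_n$ preserves $L$, and for $n=4$ the Galois conjugate form is positive definite. So all three groups are arithmetic. Their data are in Table \ref{tab}.

\begin{table}[ht]
$$
\begin{array}{c|c|c|l}
n & k & \det C & 1/|\chi(\Gamma_n)| \\ \hline
4 & \Q(\sqrt5) & 2(3-2\varphi) & 14400=2^6\cdot3^2\cdot5^2\\
8 & \Q & -2 & 696729600=2^{14}\cdot3^5\cdot5^2\cdot7\\
10 & \Q & -2 & 183936614400=2^{17}\cdot3^6\cdot5^2\cdot7\cdot11
\end{array}
$$
\caption{The groups $\Gamma_n$. Note that $3-2\varphi$ is a unit.}\label{tab}
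\end{table}

The Euler characteristics for $n=4,8$ can be read off the volumes in \cite{JKRT}. For $n=10$ we use Serre's formula $\chi(W)=\sum_T(-1)^{|T|}/|W_T|$, where $T$ runs over the sets of nodes and $1/\infty=0$ \cite{S}. Sorting the sets $T$ by their component through the branch node gives
$$\chi\big(Y(a,b,c)\big)=\frac1{(a+1)!\,(b+1)!\,(c+1)!}-\sum_{i,j,l}\frac{(-1)^{i+j+l}}{|W_{ijl}|\,(a-i)!\,(b-j)!\,(c-l)!},$$
where $0\le i\le a$, $0\le j\le b$, $0\le l\le c$, and $W_{ijl}$ is the group with diagram $Y(i,j,l)$. For $Y(1,2,7)$ this equals $-1/183936614400$. The sets containing the twelfth node contribute $-\frac12\chi(Y(1,2,6))$, which is zero because $Y(1,2,6)$ is the diagram of a lattice in $\Hy^9$.

\begin{prop}\label{prop:gcd}
Let $n\in\{4,8,10\}$. The Euler characteristics of the covers of $\Hy^n/\Gamma_n$ have greatest common divisor $1$. Those of the orientable covers have greatest common divisor at most $2$.
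\end{prop}

\begin{proof}
Write $\Gamma=\Gamma_n$, $\chi_n=|\chi(\Gamma)|$ and $n=2m$. Let $\fp$ be a prime of $k$ whose residue field has odd cardinality $r$, and put
$$s(r)=r^{m^2}\prod_{j=1}^m(r^{2j}-1).$$

The group $\Gamma(\fp)$ preserves the orientation, since its elements have determinant $1$. It is also torsion-free. Indeed, an element of prime order $a$ would have an eigenvalue $\zeta_a$ with $\zeta_a-1$ divisible by $\fp$. Then $\fp$ would lie over $a$ with ramification index at least $a-1$, which does not happen for an odd prime of $\Q$ or $\Q(\sqrt5)$.

The group $\Gamma^\pm(\fp)=\{\gamma\in\Gamma:\gamma\equiv\pm1\bmod\fp\}$ is torsion-free as well. A non-trivial element of finite order would be an involution $\gamma\equiv-1$. The idempotent $(1+\gamma)/2$ would vanish modulo $\fp$, so $\gamma=-1$, which does not preserve $\Hy^n$.

The form $q$ is non-degenerate modulo $\fp$, and its orthogonal group over the residue field has order $2s(r)$. As $\Gamma$ is generated by reflections in vectors with $q=1$, its image lies in the kernel of the spinor norm, which has order $s(r)$. The spinor norm of $-1$ is the square class of $\det C/2^{n+1}$, that is, of $\frac12\det C$. We conclude that:
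\begin{itemize}
\item $\chi(\Gamma(\fp))$ divides $s(r)\chi_n$;
\item if $\frac12\det C$ is a square modulo $\fp$, then $\chi(\Gamma^\pm(\fp))$ divides $\frac12s(r)\chi_n$.
\end{itemize}

For $n=4$, let $\fp$ be the prime over $11$ with $\varphi\equiv8$. Then $3-2\varphi\equiv9$ is a square, and
$$\tfrac12s(11)\chi_4=11^4\cdot61,\qquad s(5)\chi_4=2\cdot5^2\cdot13 .$$
Thus $\Gamma^\pm(\fp)$ and $\Gamma(\sqrt5)$ have coprime Euler characteristics.

For $n=8,10$, the number $\frac12\det C=-1$ is a square modulo $5$, and
\begin{align*}
\tfrac12s(5)\chi_8&=5^{14}\cdot13^2\cdot31\cdot313, & s(3)\chi_8&=2\cdot3^{11}\cdot13\cdot41,\\
\tfrac12s(5)\chi_{10}&=5^{23}\cdot13^2\cdot31\cdot71\cdot313\cdot521, & s(3)\chi_{10}&=2\cdot3^{19}\cdot11\cdot13\cdot41\cdot61 .
\end{align*}
In each row the only common prime is $13$. It does not divide $s(7)$, because $7$ has order $12$ modulo $13$. Thus the Euler characteristics of $\Gamma^\pm(5)$, $\Gamma(3)$ and $\Gamma(7)$ have no common factor.

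For the second assertion, replace $\Gamma^\pm(\fp)$ with its subgroup $\Gamma(\fp)$, which has index at most $2$.
\end{proof}

Now apply Theorem \ref{thm:main} to $\Gamma_n$ and to its orientation-preserving subgroup. By Proposition \ref{prop:gcd}, the value of $|\chi|$ corresponding to the index $d$ is $1$ for the former and divides $2$ for the latter. This yields Theorems \ref{thm:closed} and \ref{thm:cusped}, and Corollary \ref{cor:volumes}.

\section{Proofs}\label{sec:proofs}

It remains to prove Theorem \ref{thm:main}. We first derive it from Theorem \ref{thm:construction}, and then construct the covers required by that theorem. The notation is that of Sections \ref{sec:walls} and \ref{sec:swap}.

\subsection{The proof}

The first part of the next statement provides the seeds, and the second provides the manifolds that connect them.

\begin{thm}\label{thm:construction}
\leavevmode
\begin{enumerate}
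\item Let $\Hy^n/\Delta$ be a cover of $\OO$ and $p$ a prime. There are a subgroup $\Delta'<\Delta$ of finite index prime to $p$ and a wall $H$ that is embedded for $\Delta'$. If $\Gamma$ is cocompact and $\rho>0$, we may also require that $\Hy^n/\Delta'$ have systole greater than $\rho$, and that distinct $\Delta'$--translates of $H$ be more than $\rho$ apart.
\item Let $M_1,\dots,M_t$ be covers of $\OO$, with hypersurfaces $\Sigma_i\subset M_i$. There are a type $\tau$ of two-sided hypersurfaces and finite connected coverings $Z\to M_1$ and $Y_i\to M_i$ such that:
\begin{enumerate}
\item the preimage of $\Sigma_1$ in $Z$ has two components of type $\tau$ whose union has connected complement;
\item the preimage of $\Sigma_i$ in $Y_i$ has a component $\Sigma_i'$ of the same type as $\Sigma_i$, and every component of $Y_i\setminus\Sigma_i'$ contains a component of that preimage of type $\tau$.
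\end{enumerate}
\end{enumerate}
\end{thm}

Let us deduce Theorem \ref{thm:main}. For each prime $p$, some cover has a degree with the same $p$--adic valuation as $d$. By part (1), this cover may be assumed to contain a hypersurface. So there are finitely many covers $M_1,\dots,M_t$, with hypersurfaces $\Sigma_i\subset M_i$, whose degrees have greatest common divisor $d$. Let $\tau$, $Z$ and $Y_i$ be given by part (2).

Let $\mathcal S\subset d\Z$ be the set of degrees of the connected covers that contain a non-separating hypersurface of type $\tau$. It contains $\deg Z$, and by (S2) it is closed under addition. Let $A$ be the subgroup of $\Z$ generated by $\mathcal S$.

We claim that $\deg X\in A$ whenever a connected cover $X$ contains a hypersurface of type $\tau$, separating or not. Form $X*Z$, using the first of the two hypersurfaces in (a). The complement of the two hypersurfaces in $Z$ is connected, and every piece of $X$ is glued to it. Hence $X*Z$ is connected, and the second hypersurface does not separate it. So $\deg X+\deg Z\in\mathcal S$, which proves the claim.

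By (b), the claim applies to $Y_i$. Now form $M_i*Y_i$ along $\Sigma_i$ and $\Sigma_i'$. By (S1) and (b), the claim applies to each of its components. Therefore
$$\deg M_i=\deg(M_i*Y_i)-\deg Y_i\in A$$
for all $i$, and so $A=d\Z$. A set of positive integers that is closed under addition and generates $d\Z$ contains all large multiples of $d$. This proves the first assertion of Theorem \ref{thm:main}.

For the second assertion, consider closed covers equipped with a system of disjoint hypersurfaces. Call such a pair \emph{thick} if the following all have length greater than $\rho$: the closed geodesics, and the geodesic arcs that have both endpoints on the system and are not contained in it. By part (1) we may choose the pairs $(M_i,\Sigma_i)$ thick. Then $Z$ and $Y_i$ are thick with respect to the preimages of $\Sigma_1$ and $\Sigma_i$.

Swapping two thick pairs along members of their systems gives a thick pair. Indeed, a closed geodesic or arc as above in the new manifold either lies in one of the old manifolds, or contains an arc of the above kind that does. All the swaps we made were along members of these systems. We may therefore repeat the argument, allowing in the definition of $\mathcal S$ only thick pairs and hypersurfaces that belong to their systems.

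Theorem \ref{thm:main} is now reduced to Theorem \ref{thm:construction}.

\subsection{The construction}

We prove the three assertions of Theorem \ref{thm:construction} in turn.

\begin{proof}[Proof of (1)]
If $\Gamma$ is not cocompact, put $\rho=0$. Let $F=F_c$ be the finite set \eqref{eq:F}, with $c=q(v_0)\cosh\rho$.

Choose a prime $\fl$ of $k$ lying over a rational prime $\ell\neq p$. Let $K$ be the closure of $\Delta$ in $\Or(q,k_\fl)$, and let $K_m$ be the kernel of the action of $K$ on $L/\fl^mL$. The group $K$ is profinite, and its open normal subgroup $K_1$ is pro-$\ell$. Hence a Sylow pro-$p$ subgroup $G$ of $K$ is finite. Since $\Delta$ is dense in $K$, the subgroup
$$\Delta_m=\Delta\cap GK_m$$
has finite index prime to $p$ in $\Delta$, for every $m\geq1$.

Let $g\in G$ be different from $\pm1$. We claim that the polynomial function $\gamma\mapsto\langle\gamma v_0,g\gamma v_0\rangle$ is not constant on the algebraic group $\SO(q)$. Over an algebraic closure, $\SO(q)$ acts transitively on the quadric $q=q(v_0)$. If the function were constant, homogeneity would give a scalar $\lambda$ with $\langle x,gx\rangle=\lambda q(x)$ for all $x$. Then $g+g^{-1}=2\lambda$. An orthogonal transformation in odd dimension $n+1$ has an eigenvalue $\varepsilon=\pm1$, so $\lambda=\varepsilon$ and $(g-\varepsilon)^2=0$. As $g$ has finite order, $g=\varepsilon$, a contradiction.

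By Borel's density theorem, $\Delta\cap\SO(q)$ is Zariski dense in the connected group $\SO(q)$. Since $G$ and $F$ are finite, there is thus a vector $v\in\Delta v_0$ such that
$$\langle v,gv\rangle\notin F\qquad\text{for all } g\in G\setminus\{\pm1\}.$$

Let $\delta\in\Delta_m$, and write $\delta\in gK_m$ with $g\in G$. The numbers $\langle v,\delta v\rangle$ and $\langle v,gv\rangle$ differ by an element of $\fl^m\langle L,L\rangle$ in $k_\fl$. Again because $G$ and $F$ are finite, for all large $m$ the first number can lie in $F$ only if it equals the second. In that case $g=\pm1$ and $\langle v,\delta v\rangle=\pm q(v_0)$. So for $H=v^\perp$, any two distinct $\Delta_m$--translates of $H$ are more than $\rho$ apart or tangent at infinity. In particular, $H$ is embedded for $\Delta_m$. Tangency does not occur in the cocompact case.

Finally, if $\Gamma$ is cocompact, only finitely many conjugacy classes of non-trivial elements $\delta\in\Delta$ have translation length at most $\rho$. For each of them $\delta^{|G|}\neq1$, so $\delta^{|G|}\notin K_m$ when $m$ is large. But $K_m$ is normal in $K$ and contains the $|G|$--th power of every element of $\Delta_m$. So $\Delta_m$ meets none of these classes, and we can take $\Delta'=\Delta_m$ for $m$ large.
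\end{proof}

For part (2), write $M_i=\Hy^n/\Delta_i$, and let $H_i$ be a wall projecting to $\Sigma_i$. We shall use that the pairs of fixed points of the hyperbolic elements of a lattice are dense in $\partial\Hy^n\times\partial\Hy^n$. Consequently, given two half-spaces, some element of the lattice maps the complement of the first into the second.

\begin{proof}[Proof of (2a)]
The walls in $\Delta_1H_1$ are pairwise disjoint, and cut $\Hy^n$ into regions that fall into at most two $\Delta_1$--orbits. Every half-space contains one of these walls, so no region contains a half-space. Hence every region has at least three boundary walls.

Choose one region in each orbit and three boundary walls for each, with normal vectors $w_j\in\Gamma v_0$. Let $\fm$ be a non-zero ideal such that distinct vectors among the $\pm w_j$ remain distinct modulo $\fm L$. Let $N$ be a finite-index normal subgroup of $\Gamma$ contained in $\Gamma(\fm)$ and in every $\Delta_i$. Put $Z=\Hy^n/N$.

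All walls lie in one $\Gamma$--orbit and $N$ is normal in $\Gamma$. So all the pairs $(H,N_H)$ are conjugate, and define a single type $\tau$. This type is two-sided, because no element of $N$ sends $w_j$ to $-w_j$.

The preimage of $\Sigma_1$ in $Z$ is a union of disjoint hypersurfaces of type $\tau$. Its dual graph is finite and connected. Every vertex has valence at least three, because the three walls chosen for a region are pairwise inequivalent under $N$, and $N$ is normal. If the graph has $V$ vertices, it has at least $3V/2$ edges, so at least two edges lie outside a spanning tree. The corresponding two hypersurfaces have connected complement.
\end{proof}

\begin{proof}[Proof of (2b)]
Fix $i$ and drop it from the notation, so that $M=\Hy^n/\Delta$ and $H$ is embedded for $\Delta$. Recall that $N<\Delta$. Put $\Lambda_1=\Delta_H$ and $\Lambda_0=N_H$.

Choose a point $o\in H$, and let $P_1$ and $P_0$ be the Dirichlet polyhedra of $\Lambda_1$ and $\Lambda_0$ in $\Hy^n$ centred at $o$. Each is the preimage, under orthogonal projection to $H$, of the Dirichlet polyhedron of a lattice acting on $H$. So each is finite-sided and contains half-spaces on both sides of $H$.

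Choose half-spaces $U_+,U_-\subset P_1$ on opposite sides of $H$, at positive distance from $H$ and from the complement of $P_1$. Choose also a half-space $U\subset\inte P_0$ disjoint from $H$. Let $\delta_\pm\in\Delta$ map the complement of $U$ into $U_\pm$, and set
$$H_\pm=\delta_\pm H,\qquad o_\pm=\delta_\pm o,\qquad P_\pm=\delta_\pm P_0,\qquad \Lambda_\pm=\delta_\pm\Lambda_0\delta_\pm^{-1}=N_{H_\pm}.$$
Both $H_\pm$ and the complement of $\inte P_\pm$ are contained in $U_\pm$. By the combination theorem, the subgroup
$$\Lambda=\langle\Lambda_1,\Lambda_+,\Lambda_-\rangle<\Delta$$
is geometrically finite, with fundamental polyhedron $P=P_1\cap P_+\cap P_-$.

We have $H\cap P_1\subset P$ and $H_\pm\cap P_\pm\subset P$, hence $H\subset\Lambda_1P$ and $H_\pm\subset\Lambda_\pm P$. It follows that, for $\lambda\in\Lambda$,
\begin{equation}\label{eq:tile}
\lambda H\cap\inte P\neq\emptyset\ \Rightarrow\ \lambda\in\Lambda_1,\qquad\quad
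\lambda H_\pm\cap\inte P\neq\emptyset\ \Rightarrow\ \lambda\in\Lambda_\pm .
\end{equation}
The points $o$ and $o_\pm$ lie in $\inte P$. By convexity, so do the segments $s_\pm=[o,o_\pm]$.

Let $E\subset\Delta$ be a finite set consisting of:
\begin{itemize}
\item one element $\gamma$ for each of the finitely many walls $\gamma H\neq H$, with $\gamma\in\Delta$, that meet $s_+\cup s_-$;
\item a representative of each non-trivial coset of $\Lambda_+$ in $\Delta_{H_+}$, and of $\Lambda_-$ in $\Delta_{H_-}$.
\end{itemize}
By \eqref{eq:tile}, no element of $E$ lies in $\Lambda$. Theorem \ref{thm:BHW} gives a finite-index subgroup $\Delta''<\Delta$ that contains $\Lambda$ and avoids $E$. Put $Y=\Hy^n/\Delta''$.

The walls $H$, $H_+$ and $H_-$ project to components $\Sigma'$, $\Sigma_+$ and $\Sigma_-$ of the preimage of $\Sigma$ in $Y$. The stabiliser of $H$ in $\Delta''$ is $\Lambda_1$, so $\Sigma'$ has the same type as $\Sigma$. The stabiliser of $H_\pm$ in $\Delta''$ is exactly $\Lambda_\pm$, by the choice of $E$. So $\Sigma_\pm$ has type $\tau$.

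No $\Delta''$--translate of $H$ other than $H$ meets $s_+\cup s_-$. Otherwise some $\gamma\in E$ would satisfy $\gamma H\in\Delta''H$, and hence $\gamma\in\Delta''\Lambda_1=\Delta''$. Thus $s_\pm\setminus\{o\}$ projects into $Y\setminus\Sigma'$. In particular, $\Sigma_\pm$ is different from $\Sigma'$, and so disjoint from it.

If $Y\setminus\Sigma'$ is connected, it contains $\Sigma_+$ and we are done. Otherwise it has two components, one on each side of $\Sigma'$. Since $s_+$ and $s_-$ leave $H$ on opposite sides, one component contains $\Sigma_+$ and the other contains $\Sigma_-$.
\end{proof}

This establishes Theorem \ref{thm:construction}, and with it Theorems \ref{thm:closed}, \ref{thm:cusped} and \ref{thm:main}.

\end{document}
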